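\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\Rej}{\mathrm{Rej}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\by}{\mathbf y}

\title{Locally Testable Codes of Every Distance\\ with Nearly Optimal Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A binary code of length $n$ and distance $d$ needs $\Omega(d\log(n/d))$ parity checks, and a tester for it needs $\Omega(n/d)$ queries. We show that the two bounds can nearly be met at once, however $d$ grows with $n$.
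\begin{enumerate}
\item There are explicit linear codes of distance $d$ and redundancy $(d\log n)^{1+o(1)}$, with a tester that makes $n/d$ queries and rejects a word at distance $t$ from the code with probability $\Omega(\min\{1,t/d\})$. For example, at distance $\sqrt n$ the redundancy is $n^{1/2+o(1)}$, where that of the Reed--Muller code is about $n/2$.
\item The associated Cayley graphs show that the exponent in the bound of Arora, Barak and Steurer (2010) is nearly optimal. As $\eps\to0$, there are small-set expanders on $N$ vertices with $N^{\eps^{1+o(1)}}$ eigenvalues above $1-\eps$, and their upper bound is $N^{O(\eps)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper shows that local testability costs almost nothing in redundancy, at any distance. Through the correspondence of Gopalan, Vadhan and Zhou~\cite{GVZ}, this gives Cayley graphs with nearly extremal metric and spectral properties. We first recall the two settings. Logarithms are to base $2$.

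\subsection{Locally Testable Codes}

Let $\calC\subseteq\F_2^n$ be a linear code. Its \emph{redundancy} is $h=n-\dim\calC$, and $\dist(z,\calC)$ is the Hamming distance from a word $z$ to $\calC$. A \emph{tester} samples a dual codeword $\alpha\in\calC^\perp$, queries $z$ on the support of $\alpha$, and rejects if $\alpha\cdot z=1$. We write $\Rej(z)$ for the probability of rejection. Codewords are never rejected. For a code of distance about $d$, one asks that
\[
\Rej(z)=\Omega\bigl(\min\{1,\dist(z,\calC)/d\}\bigr)\qquad\text{for all }z .
\]

There are two elementary limits. The Hamming bound gives $h\ge\lfloor d/2\rfloor\log(2n/d)$, and BCH codes or random codes show that this is tight up to a constant factor. Also, a tester needs $\Omega(n/d)$ queries to see any of $\lfloor d/2\rfloor$ random errors with constant probability. How large must $h$ be for a locally testable code (LTC) with $O(n/d)$ queries? The question has been studied mostly at the two ends of the range of $d$.

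\begin{description}
\item[Linear distance.] Dinur, Evra, Livne, Lubotzky and Mozes~\cite{DELLM} and Panteleev and Kalachev~\cite{PK} constructed LTCs with constant rate, constant relative distance and constant query complexity. This settled the case $d=\delta n$ for small fixed $\delta$, up to factors depending on $\delta$.

\item[Constant distance.] Reed--Muller codes are testable with $O(n/d)$ queries~\cite{BKSSZ}. Their redundancy is $\binom{\log n}{<\log d}$, a polynomial in $\log n$ whose degree grows with $d$. Lifted codes do slightly better~\cite{GKS}, and affine-invariant codes containing the Reed--Muller code cannot do much better~\cite{GSVW}. Gopalan, Vadhan and Zhou~\cite{GVZ} asked about redundancy $c_d\log n$, and singled out $c_d=O(d)$ as the best one could hope for.

\item[Intermediate distance.] For $d=n^a$ with $0<a\le1/2$, the Reed--Muller redundancy is $n^{H(a)-o(1)}$, where $H(a)>a$ is the binary entropy. For $a\geq 1/2$ it is $\Omega(n)$. We know of no earlier construction with $O(n/d)$ queries and redundancy $n^{a+o(1)}$, for any $a\in(0,1)$.
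\end{description}

\subsection{Cayley Graphs}

For a set $S\subseteq\F_2^h$, the graph $\Cay(\F_2^h,S)$ joins $x$ to $x+s$ for each $s\in S$. A distribution in place of $S$ gives a weighted graph. A tested code gives two such graphs. The first has vertex set $\F_2^n/\calC$, and its generators are the cosets of the unit vectors. The second has vertex set $\calC^\perp$, and its edge weights are given by the tester. It is shown in~\cite{GVZ} that local testability corresponds to $\ell_1$ embeddability of the first graph, and also to the second graph having a spectrum like that of a noisy hypercube. One direction of the latter statement is due to Barak et al.~\cite{BGH}. Both graphs have $2^h$ vertices, so codes of small redundancy give small graphs.

\subsection{LTCs of Every Distance}

Our main result determines the best possible redundancy up to a factor $1+o(1)$ in the exponent.

\begin{Thm}\label{thm:main}
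For all integers $n_0\ge d\ge4$ there is an explicit binary linear code $\calC$, of length $n\in[n_0,2n_0]$ and distance greater than $d$, with the following properties.
\begin{enumerate}
\item Its redundancy is at most $d\log n\cdot2^{O(\Lambda^{3/4}\log\Lambda)}$, where $\Lambda=\log(d\log n)$.
\item It has a tester that makes at most $n/d$ queries and satisfies, for every $z\in\F_2^n$,
\begin{equation}\label{eq:main}
\frac1{10}\min\Bigl\{1,\frac{\dist(z,\calC)}d\Bigr\}\ \le\ \Rej(z)\ \le\ \frac12\min\Bigl\{1,\frac{\dist(z,\calC)}d\Bigr\}.
\end{equation}
\end{enumerate}
The implied constant is absolute.
\end{Thm}

Since $\log n\le\log(2n/d)\log d$, the redundancy is at most $h_0^{1+o(1)}$, where $h_0$ is the Hamming bound and the $o(1)$ tends to zero as $h_0\to\infty$. The upper bound in~\eqref{eq:main}, applied to unit vectors, says that each coordinate is queried with probability at most $1/(2d)$. In the terminology of~\cite{GVZ}, the tester has smoothness $1/(2d)$ and soundness $1/(10d)$, capped at distance $d$.

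Two special cases follow by substitution.

\begin{Cor}
For every fixed $a\in(0,1)$ there are LTCs of distance $n^a$ and redundancy $n^{a+o(1)}$ that are testable with $O(n^{1-a})$ queries. Both exponents are optimal.
\end{Cor}

\begin{Cor}
Whenever $2^{(\log\log n)^{4/5}}\le d\le n$, there are LTCs of length $\Theta(n)$, distance $d$ and redundancy $d^{1+o(1)}\log n$ that are testable with $O(n/d)$ queries.
\end{Cor}

The lower limit on $d$ in the second corollary is $(\log n)^{o(1)}$.

\paragraph{Outline of the proof.}
Think of a word as a set $x\subseteq U$. A map $f:U\to V$ defines $|V|$ parity checks, one for each fibre. We call the resulting vector a \emph{view} of $x$. If the maps are the neighbor functions of a lossless expander, then sparse words have distinct, sparse views, and the code has good distance. Local testability requires a converse: sparse views must come from a sparse word. Expansion alone does not give this.

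We obtain the converse by arranging the views like the axis-parallel planes of a three-dimensional grid. A gluing lemma shows that sparse views on the planes, if they agree on the lines, come from a sparse word. Applied recursively, it gives a lifting theorem for a general class of systems of views.

We then construct two such systems. In the \emph{hash system}, each view has only slightly more coordinates than the number of errors it must handle, but the number of views is quasi-polynomial in $\log|U|$. In the \emph{tensor system}, the number of views is nearly linear in $\log|U|$, but each view is far too long. The final code regards the union of the tensor views as a new sparse word, on a much smaller ground set, and applies the hash system to that word.

\subsection{LTCs and Nearly Extremal Cayley Graphs}

On the metric side, Theorem~\ref{thm:main} gives graphs that look locally like the $n$-dimensional hypercube and embed into $\ell_1$ at all scales up to $d$, with nearly as few vertices as counting allows.

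\begin{Cor}\label{cor:metric}
For all $n_0\ge d\ge4$ there is a connected graph $\Cay(\F_2^h,S)$ with $n_0\le|S|\le2n_0$ and $h\le(d\log n_0)^{1+o(1)}$, such that every $d$ elements of $S$ are linearly independent and the shortest-path metric, truncated at $d$, embeds into $\ell_1$ with distortion at most $5$.
\end{Cor}

On the spectral side, call a regular graph a \emph{$(\mu,\phi)$-expander} if one step of the random walk leaves every set of measure at most $\mu$ with probability at least $\phi$. Arora, Barak and Steurer~\cite{ABS} proved that a $(\mu,\Omega(1))$-expander on $N$ vertices has at most $N^{O(\eps)}/\mu$ eigenvalues above $1-\eps$. This bound governs the running time of their algorithm for small-set expansion. The Reed--Muller graphs of~\cite{BGH} have $2^{(\log N)^{\Theta(1/\log(1/\eps))}}$ such eigenvalues.

\begin{Cor}\label{cor:sse}
Let $0<\eps\le1/2$, $d=\lceil60/\eps\rceil$ and $n_0\ge d$. There is a weighted Cayley graph on $N$ vertices, with
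$\log N\le(\eps^{-1}\log n_0)^{1+o(1)}$, that is a $(2^{-d},0.9)$-expander and has at least $n_0$ eigenvalues that are at least $1-\eps$.
\end{Cor}

Take $\log n_0=\lceil\eps^{-2}\rceil$ and let $\eps\to0$. Then $\log N\le\eps^{-3-o(1)}$, so there are $N^{\eps^{1+o(1)}}$ large eigenvalues, while $1/\mu=n_0^{o(1)}$. Hence for no $a>0$ can the bound of~\cite{ABS} be improved to $N^{\eps^{1+a}}\mathrm{poly}(1/\mu)$ for all $N$ and all small $\eps$.

\subsection{Perspective}

Theorem~\ref{thm:main} falls short of the exact bound $O(d\log(n/d))$, and the loss matters at the two extremes. For fixed $d$ it gives $(\log n)^{1+o(1)}$ and not $O(\log n)$. Correspondingly, $N$ grows with $1/\eps$ in the example above, and we do not obtain $N^{\Omega(\eps)}$ eigenvalues for fixed $\eps$. For $d$ close to $n$ the redundancy bound exceeds $n$, so the theorem does not recover the results of~\cite{DELLM,PK}. Its content is that between these extremes, redundancy, distance and query complexity can all be nearly optimal together. The proof is elementary apart from one ingredient, the expanders of Kalev and Ta-Shma~\cite{KT}.

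\section{Local Testability in Terms of Syndromes}

We begin by reducing Theorem~\ref{thm:main} to a statement about light syndromes. Vectors in $\F_2^U$ are identified with subsets of $U$, so $|x|$ is the Hamming weight and $x+x'$ is the symmetric difference.

\begin{Def}\label{def:exact}
Let $G$ be a finite abelian group and let $X,\Theta$ be finite sets. A linear map $H:\F_2^{G\times X}\to\F_2^{G\times\Theta}$ has \emph{degree $W$} if there are functions $\beta_i:X\to G$ and $\theta_i:X\to\Theta$ such that
\[
H\{(\gamma,u)\}=\sum_{i=1}^W\{(\gamma+\beta_i(u),\theta_i(u))\}\qquad\text{for all }(\gamma,u).
\]
Such a map is \emph{$d$-exact} if $|G|\ge Wd$ and the following hold.
\begin{enumerate}[(E1)]
\item If $0<|x|\le d$, then $Hx\ne0$.
\item If $|Hz|\le Wd$, then $Hz=Hx$ for some $x$ with $|x|\le2|Hz|/W$.
\end{enumerate}
\end{Def}

A direct sum of copies of a $d$-exact map is $d$-exact, with the same $G$ and $W$. The identity on $\F_2^G$ is $d$-exact of degree $1$ whenever $|G|\ge d$.

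\begin{Lem}\label{lem:tester}
If $H$ is $d$-exact, then $\calC=\ker H$ has length $n=|G||X|$, distance greater than $d$ and redundancy at most $|G||\Theta|$. It has a tester that makes at most $n/d$ queries and satisfies~\eqref{eq:main}.
\end{Lem}

\begin{proof}
Only the tester needs an argument. Let $R=\lfloor|G|/(Wd)\rfloor$, so that $1/(2Wd)\le R/|G|\le1/(Wd)$. Start with $\alpha=0$. For each $\theta\in\Theta$, repeat the following $R$ times independently: choose $\gamma\in G$ uniformly, and with probability $1/2$ add row $(\gamma,\theta)$ of $H$ to $\alpha$.

For fixed $u$ and $i$, there are at most $R$ values of $\gamma$ for which $(\gamma+\beta_i(u),\theta_i(u))$ is a chosen row. So $|\alpha|\le RW|X|\le n/d$.

If $Hz$ has $n_\theta$ ones in $G\times\{\theta\}$, then
\[
1-2\Rej(z)=\E(-1)^{\alpha\cdot z}=\prod_\theta\bigl(1-n_\theta/|G|\bigr)^R.
\]
Put $\xi=R|Hz|/|G|$. The product lies between $\max\{0,1-\xi\}$ and $e^{-\xi}$. Let $t=\dist(z,\calC)$. Since $|Hz|\le Wt$, we have $\xi\le t/d$, which gives the upper bound in~\eqref{eq:main}. By (E2), $|Hz|\ge(W/2)\min\{t,d\}$, so $\xi\ge\frac14\min\{1,t/d\}$. The lower bound follows from $1-e^{-v}\ge4v/5$ for $0\le v\le1/4$.
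\end{proof}

\section{Lossless Families}

For $f:U\to V$ and $x\subseteq U$, the \emph{pushforward} $f_*x\subseteq V$ is the set of elements with an odd number of preimages in $x$. It is linear in $x$, respects composition, and satisfies $|f_*x|\le|x|$. We write $f(x)$ for the ordinary image. An element of $x$ is \emph{alone} under $f$ if no other element of $x$ has the same image. Throughout, indices are sampled uniformly and $K\ge2$.

\begin{Def}
A family of maps $(f_y:U\to V_y)_{y\in J}$ is \emph{$(K,\eta)$-lossless} if $\E_y|f_y(x)|\ge(1-\eta)|x|$ for all $x\subseteq U$ with $|x|\le K$.
\end{Def}

The property is preserved when the maps are restricted to a subset of $U$, and when they are multiplied by the identity on another set.

\begin{Lem}\label{lem:basic}
Let $(f_y)$ be $(K,\eta)$-lossless, with $\eta<1/2$.
\begin{enumerate}[(a)]
\item If $|x|\le K$, the expected number of elements of $x$ that are not alone under $f_y$ is at most $2\eta|x|$. Hence $\E_y|(f_y)_*x|\ge(1-2\eta)|x|$.
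\item Two distinct elements of $U$ have the same image with probability at most $2\eta$.
\item If $|x|+|x'|\le K$ and $(f_y)_*x=(f_y)_*x'$ for all $y$, then $x=x'$.
\item If $(g_{y,y'})_{y'\in J'}$ is a $(K,\eta')$-lossless family on $V_y$ for each $y$, then $(g_{y,y'}\circ f_y)_{y,y'}$ is $(K,\eta+\eta')$-lossless.
\end{enumerate}
\end{Lem}

\begin{proof}
A fibre containing $j\ge2$ elements of $x$ contributes $j-1\ge j/2$ to $|x|-|f_y(x)|$. This proves (a). Applying (a) to a pair gives (b), and applying it to $x+x'$ gives (c). For (d), apply the definition to $x$ and then to $f_y(x)$.
\end{proof}

Our lossless families come from multiplicity codes. Let $\calP_D$ be the space of polynomials in $\F_p[Z]$ of degree less than $D$.

\begin{Thm}[Kalev and Ta-Shma~\cite{KT}]\label{thm:KT}
Let $p$ be prime and $15\le r\le D\le p$. For every $K$ and every $x\subseteq\calP_D$ with $|x|\le K$, the set
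$\{(y,f(y),f'(y),\dots,f^{(r-1)}(y)):f\in x,\ y\in\F_p\}$
has size at least
\[
\Bigl(p-\frac{D(r+1)}2(pK)^{1/(r+1)}\Bigr)|x| .
\]
\end{Thm}

Since $r\le p$, these derivatives carry the same information as $f\bmod(Z-y)^r$. The theorem bounds the total loss over all $y$, and each $y$ contributes a nonnegative amount to that total. So for every nonempty $Y\subseteq\F_p$,
\begin{equation}\label{eq:KT}
\bigl(f\mapsto f\bmod(Z-y)^r\bigr)_{y\in Y}\ \text{ is }\ \Bigl(K,\ \frac{Dr\,(pK)^{1/r}}{|Y|}\Bigr)\text{-lossless on }\calP_D .
\end{equation}

We will also apply one map to many coordinates at once. The cost does not depend on the number of coordinates.

\begin{Lem}\label{lem:power}
If $(f_y:U\to V_y)$ is $(K,\eta)$-lossless, then for every $q$ the coordinatewise maps $(f_y^{\times q}:U^q\to V_y^q)$ form a $(K,2\eta\log K)$-lossless family.
\end{Lem}

The proof is in Appendix~\ref{app:power}.

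\section{Lifting Sparse Views}

\subsection{Restriction systems}

Let $k\ge4$ be a power of two. A \emph{block} is a dyadic interval in $[k]$, that is, a set obtained from $[k]$ by repeated halving. Suppose that each block $B$ has a nonempty finite set $J_B$ of \emph{indices}, and that each index of $B$ \emph{induces} an index of every block $B'\subseteq B$. We require that inducing is transitive and that an index induces itself.

A \emph{restriction} $\rho$ is a set of pairs $(B,y)$ with $y\in J_B$, whose blocks are disjoint. It is \emph{complete} if its blocks cover $[k]$. A block or coordinate is \emph{free} in $\rho$ if it meets no block of $\rho$. For a free block $B$, we write $\rho+(B,y)$ for $\rho\cup\{(B,y)\}$. We write $\rho\preceq\sigma$ if every pair in $\rho$ is induced by a pair in $\sigma$.

A \emph{restriction system} consists of nonempty finite sets $U_\rho$ and maps $U_\rho\to U_\sigma$ for $\rho\preceq\sigma$ that are compatible with composition. We denote the image of an element $a$ in $U_\sigma$ by $a[\sigma]$, and the pushforward of a set $x$ by $x[\sigma]$. Two elements, or two sets, \emph{agree on $\sigma$} if these are equal.

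\begin{Def}
A restriction system is \emph{$(K,\eta)$-good} if the following hold for every $\rho$.
\begin{description}
\item[(L) Losslessness.] For every free block $B$, the family $(U_\rho\to U_{\rho+(B,y)})_{y\in J_B}$ is $(K,\eta)$-lossless.
\item[(P) Patching.] Let $B_1,B_2,B_3$ be disjoint free blocks, and let $J_i'\subseteq J_{B_i}$ have density at least $1/2$. Let $u_{i,y}\in U_{\rho+(B_i,y)}$ be given for $y\in J_i'$. Suppose that $u_{i,y}$ and $u_{i',y'}$ agree on $\rho+(B_i,y)+(B_{i'},y')$ whenever $i\ne i'$. Then the $u_{i,y}$ are the images of a single $u\in U_\rho$.
\end{description}
\end{Def}

A \emph{leaf} is a restriction with exactly two blocks of each of the sizes $k/4,k/8,\dots,1$, and no other blocks. It has two free coordinates. Its \emph{shape} is its set of blocks. There are $6^{\log k-1}\le k^3$ shapes, since at each size two of four available blocks are chosen.

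A collection of sets $x_\lambda\subseteq U_\lambda$, one for each leaf $\lambda$, is \emph{compatible} if $x_\lambda$ and $x_{\lambda'}$ agree on every complete $\sigma$ with $\lambda,\lambda'\preceq\sigma$. The views $z[\lambda]$ of any $z\subseteq U_\emptyset$ are compatible, however large $z$ is. Here is the main result of this section.

\begin{Thm}[Lifting]\label{thm:lift}
Consider a $(K,\eta)$-good system with $\eta\le\min\{10^{-3},1/(16\log k)\}$.
\begin{enumerate}[(a)]
\item If $x\subseteq U_\emptyset$ and $|x|\le K$, then the average of $|x[\lambda]|$ over the leaves of any one shape is at least $\frac34|x|$.
\item If $(x_\lambda)$ is compatible and $|x_\lambda|\le K_0\le K/6$ for all $\lambda$, then there is $x\subseteq U_\emptyset$ with $|x|\le2K_0$ and $x[\lambda]=x_\lambda$ for all $\lambda$.
\end{enumerate}
\end{Thm}

\subsection{Gluing in three directions}

Fix a $(K,\eta)$-good system with $\eta\le10^{-3}$, a restriction $\rho$, and disjoint free blocks $B_1,B_2,B_3$. Write $J_i=J_{B_i}$. The restrictions obtained from $\rho$ by adding one, two or three of these blocks will be called \emph{planes}, \emph{lines} and \emph{points}. We picture them as the axis-parallel planes, lines and points of the grid $J_1\times J_2\times J_3$. The plane $\rho+(B_i,y)$ has \emph{direction} $i$ and is denoted $(i,y)$.

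\begin{Lem}[Gluing]\label{lem:glue}
For each plane $(i,y)$ let $x_{i,y}\subseteq U_{(i,y)}$ have size at most $K_1\le K/3$. Suppose that any two of these sets in different directions agree on their common line. Then there is $x\subseteq U_\rho$ with $|x|\le K_1/(1-2\eta)$ whose pushforwards to the planes are the sets $x_{i,y}$.
\end{Lem}

We find $x$ one element at a time.

\begin{Claim}\label{clm:step}
Suppose the sets $x_{i,y}$ agree on lines, have size at most $K$, and are not all empty. Then there is $u\in U_\rho$ such that, in each direction, at least $3/4$ of the planes $(i,y)$ satisfy $u[(i,y)]\in x_{i,y}$.
\end{Claim}

\begin{proof}
\emph{Step 1: most elements lie in triangles.}
At a point $\by=(y_1,y_2,y_3)$, the three sets $x_{i,y_i}$ have a common pushforward $x_\by$. Put $\omega_i=\E_y|x_{i,y}|$ and $\omega=\E_\by|x_\by|$. The maps from a plane to its points form a $(K,2\eta)$-lossless family. So the expected number of elements of $x_{i,y_i}$ that are not alone at $\by$ is at most $4\eta\omega_i$, and
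\[
(1-4\eta)\omega_i\le\omega\le\omega_i .
\]
In particular $\omega>0$.

A \emph{triangle at $\by$} is a triple $(a_1,a_2,a_3)$, with $a_i\in x_{i,y_i}$, whose members have the same image at $\by$ and are each alone there. Every element of $x_\by$ has a preimage in each of the three sets, and it yields a triangle unless one of these preimages is not alone. Thus, for each $i$, the expected number of triangles at $\by$ is at least
\begin{equation}\label{eq:triangles}
\omega-\frac{12\eta\,\omega}{1-4\eta}\ \ge\ (1-16\eta)\,\omega_i .
\end{equation}
An element lies in at most one triangle at $\by$. If it lies in one, we say it is \emph{covered} at $\by$.

Two members of a triangle are called \emph{partners}. Partners $a,b$ agree on their common line. To see this, note that $a$ is alone at the point of the triangle, hence also on the line. So its image on the line belongs to the common pushforward of the two sets, and has a preimage $b'$ in the set containing $b$. Now $b'$ and $b$ have the same image at the point, where $b$ is alone, so $b'=b$.

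It follows that an element has at most one partner in each plane. Indeed, two such partners agree on the common line, and one of them is alone at some point of that line.

\smallskip
\emph{Step 2: choosing one element in each plane.}
Let $(a,b,c)$ be a triangle at a point $\by^0$. Define three numbers:
\begin{itemize}
\item $\delta_1$ is the fraction of the points of the plane $(1,y_1^0)$ at which $a$ is not covered;
\item $\delta_2$ is the fraction of the points of the plane $(2,y_2^0)$ at which $b$ is not covered;
\item $\delta_3$ is the fraction of the points $(y_1^0,y_2^0,y_3)$, $y_3\in J_3$, at which $a$ is not covered.
\end{itemize}
The definitions of $\delta_1$ and $\delta_3$ make sense for every pair $(\by^0,a)$ with $a\in x_{1,y_1^0}$. By~\eqref{eq:triangles}, their averages over these pairs are at most $16\eta$, and the pairs that come from triangles have density at least $1-16\eta$. The same reasoning applies to $\delta_2$. So we can fix a triangle with
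\[
\delta_1+\delta_2+\delta_3\le\frac{48\eta}{1-16\eta}\le\frac1{20}.
\]

Let $u_{1,y}$ be the partner of $b$ in the plane $(1,y)$. Let $u_{2,y}$ and $u_{3,y}$ be the partners of $a$ in the planes $(2,y)$ and $(3,y)$. Where no partner exists, choose any element of $U_{(i,y)}$. Call a point $\by$ \emph{good} if $u_{i,y_i}\in x_{i,y_i}$ for all $i$ and these three elements agree on $\by$. Otherwise call it \emph{bad}.

For at least $19/20$ of the points $\by$, the element $a$ is covered at $(y_1^0,y_2,y_3)$ and at $(y_1^0,y_2^0,y_3)$, and $b$ is covered at $(y_1,y_2^0,y_3)$. By the uniqueness of partners, the three triangles are, in this order,
\[
(a,u_{2,y_2},u_{3,y_3}),\qquad(a,b,u_{3,y_3}),\qquad(u_{1,y_1},b,u_{3,y_3}).
\]
So $u_{1,y_1}$ and $u_{2,y_2}$ are both partners of $u_{3,y_3}$, and each agrees with it on a line through $\by$. Therefore $\by$ is good.

\smallskip
\emph{Step 3: patching.}
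Call a plane \emph{reliable} if at most $1/3$ of its points are bad. By Markov's inequality, at least $17/20$ of the planes in each direction are reliable. A reliable plane contains a good point, so it satisfies $u_{i,y}\in x_{i,y}$.

We show that the elements chosen in two reliable planes agree on their common line. By symmetry, suppose that $u_{1,y_1}$ and $u_{2,y_2}$ do not. By Lemma~\ref{lem:basic}(b), they differ at $(y_1,y_2,y_3)$ for at least a $1-2\eta$ fraction of the $y_3$. For each such $y_3$, the element $u_{3,y_3}$ differs from one of the two at that point, and hence on their common line. At least a $1-2\eta$ fraction of the points of that line are then bad. So one of the two planes has at least a $(1-2\eta)^2/2>1/3$ fraction of bad points, and it is not reliable.

Applying (P) to the reliable planes gives the required $u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
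While some set is nonempty, take $u$ from Claim~\ref{clm:step} and replace each $x_{i,y}$ by $x_{i,y}+\{u[(i,y)]\}$. The sets still agree on lines. Each step lowers $\E_y|x_{1,y}|$ by at least $3/4-1/4=1/2$, so there are at most $2K_1$ steps. Each step adds at most one element to any set, so all sizes remain at most $3K_1\le K$, and the claim continues to apply.

Let $x$ be the sum of the elements found. It has the required pushforwards, and $|x|\le2K_1\le K$. Lemma~\ref{lem:basic}(a) now gives $(1-2\eta)|x|\le K_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}

Let $D=2\log k-2$, so that $2D\eta\le1/4$. The maps from $U_\emptyset$ to the leaves of one shape are composed of $D$ lossless steps. Part (a) therefore follows from Lemma~\ref{lem:basic}(a,d).

For part (b), let $b_1,\dots,b_D$ be the sequence $k/4,k/4,k/8,k/8,\dots,1,1$. Say that $\rho$ has \emph{depth} $j$ if its blocks have sizes $b_1,\dots,b_j$. We prove the following by downward induction on $j$:
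\begin{quote}
for every $\rho$ of depth $j$ there is $x_\rho\subseteq U_\rho$, of size at most $K_0(1-2\eta)^{j-D}\le2K_0$, with $x_\rho[\lambda]=x_\lambda$ for all leaves $\lambda\supseteq\rho$.
\end{quote}
The case $j=D$ is given, and the case $j=0$ is the theorem.

Let $\rho$ have depth $j<D$. Its free coordinates form four blocks of size $b_{j+1}$ if $j$ is even, and three if $j$ is odd. Choose three of them, $B_1,B_2,B_3$. The planes $\rho+(B_i,y)$ have depth $j+1$, so the induction hypothesis gives a set on each plane.

We check that the sets on $\rho_1=\rho+(B_1,y_1)$ and $\rho_2=\rho+(B_2,y_2)$ agree on the line $\rho_1\cup\rho_2$. The other pairs of directions are treated in the same way. Complete this line to a restriction $\sigma$ by choosing any indices for the one or two remaining free blocks of size $b_{j+1}$. For $i=1,2$, extend $\rho_i$ to a leaf $\lambda_i$ by adding blocks of sizes $b_{j+2},\dots,b_D$. Each added block lies inside a block of $\sigma$, and we give it the induced index. Then $\lambda_i\preceq\sigma$, and compatibility gives
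\[
x_{\rho_1}[\sigma]=x_{\lambda_1}[\sigma]=x_{\lambda_2}[\sigma]=x_{\rho_2}[\sigma].
\]
As $\sigma$ varies, the maps from the line to $U_\sigma$ form a $(K,2\eta)$-lossless family. The two sets have total size at most $4K_0\le K$, so they agree on the line by Lemma~\ref{lem:basic}(c).

Lemma~\ref{lem:glue} now gives a set $x_\rho$ of the stated size that pushes forward to the sets on all the planes. A leaf $\lambda\supseteq\rho$ uses two of the four free blocks of size $b_{j+1}$ if $j$ is even, and one of the three if $j$ is odd. In both cases it uses some $B_i$, so it contains one of the planes. Hence $x_\rho[\lambda]=x_\lambda$. \qed

\section{Locally Testable Codes from Restriction Systems}

In this section $p$ is a prime and $G=\calP_r\cong\F_p^r$. The ground sets are built from $\F_p$, but pushforwards are still taken modulo $2$.

\subsection{The hash system}

Let $M\geq4$ be a power of two, and let $A=A_1\times\dots\times A_M$, with each $A_i\subseteq\F_p$ nonempty. Let $(\ell_y)_{y\in J}$ be a list of linear maps $\F_p^M\to G$, written $\ell_y(a)=\sum_ia_i\ell_{y,i}$. The \emph{hash system} is a restriction system on $[M]$. Every block has index set $J$, and an index induces the same index on sub-blocks. We put
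\[
U_\rho=G\times\prod_{i\text{ free in }\rho}A_i .
\]
When a coordinate $i$ is restricted with index $y$, the entry $a_i$ is deleted and $a_i\ell_{y,i}$ is added to the $G$-component.

\begin{Lem}\label{lem:hash}
If the maps $(\gamma,a)\mapsto\gamma+\ell_y(a)$ form a $(K,\eta)$-lossless family on $G\times\F_p^M$, then the hash system is $(K,\eta)$-good.
\end{Lem}

\begin{proof}
The family in (L) is obtained from the given one by restricting to vectors $a$ supported on $B$ and carrying the other free coordinates along. So it is lossless.

In (P), the element $u_{i,y}$ records the free coordinates outside $B_i$. Every element of direction $1$ records the same values outside $B_1\cup B_2$ as every element of direction $2$, and likewise for the other pairs of directions. So all the recorded values come from one assignment $a$ to the free coordinates of $\rho$. There is a unique $\gamma_{i,y}\in G$ for which $(\gamma_{i,y},a)$ maps to $u_{i,y}$. Agreement on lines says that $\gamma_{i,y}=\gamma_{i',y'}$ whenever $i\ne i'$. Hence all the $\gamma_{i,y}$ are equal.
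\end{proof}

\subsection{The tensor system}

Let $k\geq4$ be a power of two and let $V=\F_p^s$. Let $Y\subseteq\F_p$, and let $E_y:V\otimes V\to V$ be linear maps for $y\in Y$. Call a block of $[k]$ with at least two elements a \emph{node}. An index of a block $B$ assigns an element of $Y$ to every node contained in $B$, and it induces indices by restriction. A singleton block has just one index. An index $\by$ of $B$ defines a linear map $E_{B,\by}:V^{\otimes B}\to V$. For a singleton this is the identity, and for a node with halves $B',B''$ it is
\[
E_{B,\by}=E_{\by(B)}\circ(E_{B',\by}\otimes E_{B'',\by}).
\]

To allow every dimension $m<s^k$, we use a direct sum of $k$ tensor products. Write $m=\sum_{j=1}^km_js^{j-1}$ with $0\le m_j<s$. Choose subspaces $P_{j,i}\subseteq V$ of dimension $s$ for $i<j$, dimension $m_j$ for $i=j$, and dimension $1$ for $i>j$. The \emph{tensor system} has the sets
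\[
U_\rho=G\times X_\rho,\qquad
X_\rho=\bigoplus_{j=1}^k\Bigl(\bigotimes_{i\text{ free in }\rho}P_{j,i}\Bigr)\otimes\Bigl(\bigotimes_{(B,\by)\in\rho}V\Bigr).
\]
Thus $\dim X_\emptyset=m$. The map $U_\rho\to U_\sigma$ leaves the $G$-component unchanged. In each summand, it includes $P_{j,i}$ into $V$ for the newly restricted coordinates $i$. It then applies $E_y$, from the bottom up, at each node that lies inside a block of $\sigma$ but not inside a block of $\rho$, where $y$ is the value that $\sigma$ assigns to the node. Operations at disjoint nodes commute, so these maps are compatible with composition.

We call the restrictions $\{([k],\by)\}$ \emph{roots}.

\begin{Lem}\label{lem:tensor}
Let $\eta<1/4$, and suppose $(E_y^{\times q})_{y\in Y}$ is $(K,\eta/k)$-lossless for every $q$. Then the tensor system is $(K,\eta)$-good. Moreover, for every $\sigma$, the maps from $U_\sigma$ to the roots above $\sigma$ form a $(K,\eta)$-lossless family.
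\end{Lem}

\begin{proof}
In suitable bases, the operation at one node is a coordinatewise power of $E_y$, times the identity on $G$. There are fewer than $k$ nodes. So Lemma~\ref{lem:basic}(d) gives (L) and the last assertion. It also shows that $(E_{B,\by})_{\by\in J_B}$ is $(K,\eta)$-lossless for each $B$.

In (P), all the given elements have the same $G$-component, and we can treat each summand separately. A summand has the form $Q_1\otimes Q_2\otimes Q_3\otimes\Sigma$, where $Q_i\subseteq V^{\otimes B_i}$. The map $(E_{B_i,\by})_{\by\in J_i'}$ from $Q_i$ to $V_i=V^{J_i'}$ is injective, by Lemma~\ref{lem:basic}(b) and $2\eta<1/2$. We use it to regard $Q_i$ as a subspace of $V_i$.

The elements of direction $1$ together form a tensor in $V_1\otimes Q_2\otimes Q_3\otimes\Sigma$, and similarly for the other two directions. Agreement on lines says that these three tensors are equal in $V_1\otimes V_2\otimes V_3\otimes\Sigma$. Their common value lies in
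\[
(V_1\otimes Q_2\otimes Q_3\otimes\Sigma)\cap(Q_1\otimes V_2\otimes Q_3\otimes\Sigma)=Q_1\otimes Q_2\otimes Q_3\otimes\Sigma,
\]
and it is the required element.
\end{proof}

\subsection{Setting the parameters}

Fix $n_0$ and $d$ as in Theorem~\ref{thm:main}, and from now on let $\Lambda=\lceil\log(d\log n_0)\rceil$. We may assume that $\Lambda$ exceeds a large constant. Otherwise $n_0$ is bounded, and we apply Lemma~\ref{lem:tester} to the identity map. Put
\[
L=\Lambda^{1/4}\log\Lambda,\qquad\eta=2/\Lambda,
\]
and choose a prime $p$ with $\sqrt\Lambda\le\log p\le\sqrt\Lambda+1$. Factors of the form $2^{O(\sqrt\Lambda L)}$ are within the loss allowed by the theorem. The integers $r$ and $m\le\log n_0$ will be chosen last, and none of the quantities defined before them depends on their values.

\paragraph{The tensor system.}
Let $k$ be the power of two in $[\Lambda^{3/4},2\Lambda^{3/4})$, and put
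\[
s_0=3\Lambda,\qquad t=\lceil(\log n_0)^{1/k}\rceil,\qquad s=s_0t,\qquad c=\Lambda^5s .
\]
Then $s^k>\log n_0$ and $c\le6\Lambda^6(\log n_0)^{1/k}=2^{O(\Lambda^{1/4})}$. In particular $ss_0\le c\le p$. Fix $Y\subseteq\F_p$ of size $c$.

Identify $V\otimes V$ with $(\calP_{ss_0})^t$ and $V$ with $(\calP_{s_0})^t$. Let $E_y$ reduce each of the $t$ polynomials modulo $(Z-y)^{s_0}$. For $K_*=2^{2\Lambda}$ we have $(pK_*)^{1/s_0}\le2$. By~\eqref{eq:KT} and Lemma~\ref{lem:power}, every coordinatewise power of $(E_y)$ is lossless for sets of size at most $K_*$, with error at most
\[
4\Lambda\cdot\frac{2ss_0^2}c=\frac{72}{\Lambda^2}\le\frac\eta k .
\]
So Lemma~\ref{lem:tensor} applies, with $K_*$ in place of $K$. The number $w$ of leaves of the tensor system satisfies
\begin{equation}\label{eq:w}
w\le k^3c^k\le\log n_0\cdot2^{O(\sqrt\Lambda L)} .
\end{equation}

\paragraph{Coordinates for the leaves.}
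For a shape $\tau$, let $N_\tau$ be the set of nodes contained in its blocks. The leaves of shape $\tau$ correspond to the assignments $\by\in Y^{N_\tau}$. They all have the same space $X_\lambda$, which we call $X_\tau$, and $\dim X_\tau\le ks^{2\log k}$. Let $M$ be the least power of two with $M\ge k+ks^{2\log k}$. Then $M\geq\Lambda$ and $\log M=O(L)$. By choosing a basis and padding with zeros, we regard
\[
A_\tau=Y^{N_\tau}\times X_\tau
\]
as a product set in $\F_p^M$. In the same way, we fix one encoding in $\F_p^M$ of the pairs consisting of a root and an element of its space $X_\rho=V^k$.

At most two nodes of each size lie outside $N_\tau$. For each assignment $\by'$ of elements of $Y$ to these nodes, define
\[
\phi_{\tau,\by'}(\by,v)=\bigl((\by,\by'),\ \text{the image of $v$ at the root }(\by,\by')\bigr).
\]
The linear map applied to $v$ depends only on $\tau$ and $\by'$, and not on $\by$. So $\phi_{\tau,\by'}$ extends to an \emph{affine} map $\F_p^M\to\F_p^M$. Let $\Phi$ be the list of all these maps. Then
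\[
|\Phi|\le k^3c^{2\log k}=2^{O(L)} .
\]

\paragraph{The hash system.}
For $y\in\F_p$, define the \emph{base hash} $g_y:\F_p^M\to G$ by
\[
g_y(a)=\Bigl(\sum_{i=1}^Ma_iZ^{r+i-1}\Bigr)\bmod(Z-y)^r .
\]
The list $(\ell_y)_{y\in J}$ contains, for each base hash $g$, the linear part of $g\circ\phi$ for every $\phi\in\Phi$, together with $\Lambda|\Phi|$ copies of $g$ itself. So $|J|=(\Lambda+1)|\Phi|p=2^{O(\sqrt\Lambda)}$. The number $w'$ of leaves of a hash system with this list satisfies
\begin{equation}\label{eq:w'}
w'\le M^3|J|^{2\log M}=2^{O(\sqrt\Lambda L)} .
\end{equation}
Put
\[
W=ww',\qquad K=12|\Phi|Wd .
\]
By~\eqref{eq:w} and~\eqref{eq:w'}, $K\le d\log n_0\cdot2^{O(\sqrt\Lambda L)}\le K_*$.

Now let $P=2M\Lambda^2$, so that $\log P=O(L)=o(\sqrt\Lambda)$, and choose
\[
r=15+\Bigl\lceil\frac{\log(pK)}{\log(p/P)}\Bigr\rceil=O(\sqrt\Lambda).
\]
Then $pK\le(p/P)^r\le p^{17}K$. Hence
\begin{equation}\label{eq:G}
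K\le|G|=p^r\le p^{17}P^rK\le d\log n_0\cdot2^{O(\sqrt\Lambda L)} .
\end{equation}

Identify $(\gamma,a)\in G\times\F_p^M$ with the polynomial $\gamma+\sum_ia_iZ^{r+i-1}\in\calP_{r+M}$. Its residue modulo $(Z-y)^r$ is $\gamma+g_y(a)$. We have $r+M\le p$ and $(pK)^{1/r}\le p/P$. So~\eqref{eq:KT} shows that
\begin{equation}\label{eq:base}
\bigl((\gamma,a)\mapsto\gamma+g_y(a)\bigr)_{y\in\F_p}\ \text{ is }(K,1/\Lambda)\text{-lossless},
\end{equation}
because $(r+M)r/P\le1/\Lambda$. The copies of the base hashes make up all but a $1/(\Lambda+1)$ fraction of the list. By Lemma~\ref{lem:hash}, the hash system on $G\times A_\tau$ is therefore $(K,\eta)$-good for each $\tau$. Since $\log k$ and $\log M$ are $o(\Lambda)$, Theorem~\ref{thm:lift} applies to the tensor system and to these hash systems.

\subsection{Composing the two systems}

Let $X=X_\emptyset\cong\F_p^m$. We use $\lambda$ for leaves of the tensor system and $\nu$ for leaves of the hash systems. A subset of $G\times A_\tau$ is the same thing as a collection of subsets of the sets $U_\lambda$, one for each leaf $\lambda$ of shape $\tau$. For $z\subseteq G\times X$, let $\Psi_\tau z\subseteq G\times A_\tau$ be the set given by the collection $(z[\lambda])$. Our parity-check map is
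\[
Hz=\bigl((\Psi_\tau z)[\nu]\bigr)_{\tau,\nu}.
\]
A coordinate of $Hz$ consists of an element of $G$ together with $\tau$, $\nu$ and the values of the two free coordinates of $\nu$. So $H$ maps into $\F_2^{G\times\Theta}$, where $|\Theta|\le k^3w'p^2$. A singleton $\{(\gamma,u)\}$ contributes one term for each pair $(\lambda,\nu)$, and that term has the form $(\gamma+\beta(u),\theta(u))$. Hence $H$ has degree $W$.

\begin{Lem}\label{lem:exact}
The map $H$ is $d$-exact.
\end{Lem}

\begin{proof}
We have $|G|\ge Wd$ by~\eqref{eq:G}. Suppose that $|x|\le K$ and that $|\Psi_\tau x|\le K$ for all $\tau$. Two applications of Theorem~\ref{thm:lift}(a) give
\begin{equation}\label{eq:forward}
|Hx|\ \ge\ \frac34w'\sum_\tau|\Psi_\tau x|\ \ge\ \frac9{16}W|x| .
\end{equation}
If $|x|\le d$, then $|\Psi_\tau x|\le wd\le K$, so~\eqref{eq:forward} proves (E1). To prove (E2), let $|Hz|\le Wd$.

\smallskip
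\emph{Step 1: lifting in the hash systems.}
For each $\tau$, the sets $(\Psi_\tau z)[\nu]$ are compatible and have size at most $Wd$. Theorem~\ref{thm:lift}(b) gives $v_\tau\subseteq G\times A_\tau$ with
\begin{equation}\label{eq:v}
|v_\tau|\le2Wd,\qquad v_\tau[\nu]=(\Psi_\tau z)[\nu]\quad\text{for all }\nu .
\end{equation}
For $y\in J$, the restriction $\{([M],y)\}$ lies above any leaf whose indices all equal $y$. So $v_\tau$ and $\Psi_\tau z$ have the same pushforward under $(\gamma,a)\mapsto\gamma+\ell_y(a)$. Adding a constant only translates a pushforward. By the choice of the list, they therefore have the same pushforward under
\begin{equation}\label{eq:sketch}
(\gamma,a)\mapsto\gamma+g_y(\phi(a))\qquad\text{for all }y\in\F_p\text{ and }\phi\in\Phi .
\end{equation}

\emph{Step 2: the lifts are compatible in the tensor system.}
Write $v_\tau$ as a collection $(v_\lambda)$, over the leaves of shape $\tau$. Define a linear map from subsets of $G\times A_\tau$ to subsets of $G\times\F_p^M$ by
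\[
\Gamma_\tau=\sum_{\by'}(\id_G\times\phi_{\tau,\by'})_* .
\]
Each root $\rho$ lies above exactly one leaf $\lambda$ of shape $\tau$, and the part of $\Gamma_\tau v_\tau$ labelled by $\rho$ is $v_\lambda[\rho]$. Likewise, the part of $\Gamma_\tau\Psi_\tau z$ labelled by $\rho$ is $z[\rho]$. So $\Gamma_\tau\Psi_\tau z$ does not depend on $\tau$.

By~\eqref{eq:sketch}, the sets $\Gamma_\tau v_\tau$ and $\Gamma_\tau\Psi_\tau z$ have the same pushforward under every map in~\eqref{eq:base}. Hence so do $\Gamma_\tau v_\tau$ and $\Gamma_{\tau'}v_{\tau'}$, for any two shapes $\tau,\tau'$. These two sets have size at most $2|\Phi|Wd\le K/2$ each, so they are equal by Lemma~\ref{lem:basic}(c). In other words, $v_\lambda$ and $v_{\lambda'}$ agree on every root that lies above both leaves.

Now let $\sigma$ be complete, with $\lambda,\lambda'\preceq\sigma$. The sets $v_\lambda[\sigma]$ and $v_{\lambda'}[\sigma]$ have size at most $2Wd$ and agree on all roots above $\sigma$. By the last assertion of Lemma~\ref{lem:tensor} and by Lemma~\ref{lem:basic}(c), they are equal. So the collection $(v_\lambda)$, taken over all leaves, is compatible.

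\smallskip
\emph{Step 3: lifting in the tensor system.}
Since $2Wd\le K/6$, Theorem~\ref{thm:lift}(b) gives $x\subseteq G\times X$ with $|x|\le4Wd$ and $\Psi_\tau x=v_\tau$ for all $\tau$. By~\eqref{eq:v}, $Hx=Hz$. Both $|x|$ and $|\Psi_\tau x|=|v_\tau|$ are at most $K$, so~\eqref{eq:forward} applies and gives $|x|\le2|Hz|/W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n_0\le|G|$, apply Lemma~\ref{lem:tester} to the identity map over the group $\mathbb Z/n_0\mathbb Z$. The redundancy $n_0$ is within the claimed bound by~\eqref{eq:G}.

Otherwise, let $m$ be the largest integer with $|G|p^m\le n_0$. Then $m\le\log n_0<s^k$. Apply Lemma~\ref{lem:tester} to the direct sum of $\lceil n_0/(|G|p^m)\rceil\le p$ copies of $H$. The length lies in $[n_0,2n_0]$. By~\eqref{eq:w'} and~\eqref{eq:G}, the redundancy is at most
\[
p\cdot|G|\cdot k^3w'p^2\ \le\ d\log n_0\cdot2^{O(\Lambda^{3/4}\log\Lambda)} .
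\]
All the maps used are given by explicit polynomial arithmetic over $\F_p$.
\end{proof}

\subsection{Relation to previous work}

\paragraph{Products of lossless expanders.}
The closest earlier construction is that of Lin and Hsieh~\cite{LH}, who obtain asymptotically good LTCs from a balanced product of two lossless expanders. Adding several hashes in one common group, as the hash system does, is an abelian instance of the lifted and balanced products of~\cite{PK,BE}. The analysis in~\cite{LH} requires the expansion error of one factor to be smaller than the reciprocal of the right degree of the other. This fails for the highly unbalanced expanders that small redundancy calls for. Using three directions removes the requirement. The idea of building such expanders from algebraic codes goes back to Guruswami, Umans and Vadhan~\cite{GUV}.

\paragraph{Agreement between planes.}
Step 3 of Claim~\ref{clm:step} is the argument used to test tensor codes on planes, by Ben-Sasson and Sudan~\cite{BS} and Viderman~\cite{Vid}, following Raz and Safra~\cite{RS}. In those works each plane carries a single local codeword. Gotlib and Kaufman~\cite{GK} study agreement between lists of local assignments. In Lemma~\ref{lem:glue} the lists are long, their entries cancel modulo $2$, and the conclusion is exact.

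\paragraph{Recursion and composition.}
Alternating tensor products with a step that restores the parameters is the strategy of Meir~\cite{Meir} and of Kopparty, Meir, Ron-Zewi and Saraf~\cite{KMRS}. Our last step is modelled on proof composition~\cite{AS}. We encode all the tensor views of one shape together, so they share one set of parity checks. Encoding each view separately would cost a second factor of $\log n$.

\section{Consequences for Cayley Graphs}

Both corollaries follow from Theorem~\ref{thm:main} by the arguments of~\cite{GVZ,BGH}. We include them because our soundness is capped at distance $d$.

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
Take the graph on $\F_2^n/\calC$ generated by the cosets of the unit vectors. Every $d$ generators are independent, since $\calC$ has distance greater than $d$. The distance between the cosets of $z$ and $z'$ is $\dist(z+z',\calC)$. Map the coset of $z$ to the $\{0,1\}$-valued function $\alpha\mapsto\alpha\cdot z$, in $L_1$ of the tester's distribution. The images of $z$ and $z'$ are at distance $\Rej(z+z')$, and~\eqref{eq:main} bounds the distortion by $5$.
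\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sse}]
Take the graph on $\calC^\perp$ in which one step adds $60$ independent samples of the tester. It has $N=2^h$ vertices. Its eigenvectors are the characters $\alpha\mapsto(-1)^{\alpha\cdot z}$, one for each coset of $\calC$, with eigenvalues $(1-2\Rej(z))^{60}$. By~\eqref{eq:main}, the $n$ unit vectors give eigenvalues at least $1-60/d\ge1-\eps$. Every coset with $\dist(z,\calC)>d/4$ gives an eigenvalue at most $0.95^{60}<0.05$.

Let $\Pi$ be the orthogonal projection onto the span of the characters with $\dist(z,\calC)\le d/4$. A function $f$ in its range is a polynomial of degree at most $d/4$ in the signs $(-1)^{\alpha_i}$. For uniform $\alpha\in\calC^\perp$ these signs are $d$-wise independent. So the second and fourth moments of $f$ are the same as on the full cube, and Bonami's lemma~\cite{OD} gives $\|f\|_4\le3^{d/8}\|f\|_2$. For a set $S$ of measure $\mu$, H\"older's inequality gives
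\[
\|\Pi1_S\|_2^2=\langle1_S,\Pi1_S\rangle\le\mu^{3/4}\,3^{d/8}\,\|\Pi1_S\|_2 ,
\]
so $\|\Pi1_S\|_2^2\le3^{d/4}\mu^{3/2}$. A step from a random vertex of $S$ therefore stays in $S$ with probability at most $0.05+3^{d/4}\mu^{1/2}$. This is less than $0.1$ when $\mu\le2^{-d}$, because $d\ge120$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:power}}\label{app:power}

We show by induction on $q$ that every nonempty $x\subseteq U^q$ with $|x|\le K$ satisfies
\[
|x|-\E_y|f_y^{\times q}(x)|\le2\eta|x|\log|x| .
\]
For $q=0$ both sides are zero. For $q\ge1$, split $x$ by its first coordinate. For each value $u$ that occurs, let $x_u\subseteq U^{q-1}$ be the corresponding class and let $n_u=|x_u|$. Put $S_j=\{u:n_u\ge j\}$ for $1\le j\le\max_un_u$. Then $1\le|S_j|\le K$ and $\sum_j|S_j|=|x|$.

Fix $y$. In each fibre of $f_y$ that meets $S_1$, select one $u$ with $n_u$ as large as possible. The selected values of $n_u$ sum to $\sum_j|f_y(S_j)|$, and the selected classes have images with distinct first coordinates. Therefore
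\[
|f_y^{\times q}(x)|\ \ge\ \sum_j|f_y(S_j)|-\sum_u\bigl(n_u-|f_y^{\times(q-1)}(x_u)|\bigr).
\]
We have $|S_j|-\E_y|f_y(S_j)|\le2\eta(|S_j|-1)$. Indeed, the left side is zero if $|S_j|=1$, and it is at most $\eta|S_j|$ otherwise. Taking expectations and using the induction hypothesis, we get
\[
|x|-\E_y|f_y^{\times q}(x)|\ \le\ 2\eta\bigl(|x|-\max_un_u\bigr)+2\eta\sum_un_u\log n_u .
\]
Every class other than one largest class has $n_u\le|x|/2$. So $|x|-\max_un_u\le\sum_un_u\log(|x|/n_u)$, and the right side above is at most $2\eta|x|\log|x|$. \qed

\end{document}
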